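\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\was}{\operatorname{Wass}}

\begin{document}
\title[Continuity of the density of states]{Continuity of the density of states of the two-dimensional Anderson model at all energies and disorders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The density of states is the most basic spectral quantity of a disordered system. For the Anderson model with a bounded single-site density, Wegner's estimate shows that it exists as a bounded function. It is expected to be continuous at every energy, whether or not the states there are localized. On $\Z^d$ with $d\geq 2$, however, continuity has been available only at strong disorder, in regions of localization, or for potentials with a Cauchy component. In this paper we prove that on $\Z^2$ the density of states is locally H\"older continuous at all energies, for every strength of the disorder and every constant magnetic field. The single-site density need only have bounded variation and a finite moment of some positive order, so the uniform and Gaussian laws are included. The finite-volume densities converge locally uniformly, at a polynomial rate. In every dimension $d\geq 2$, we prove that the density of states is infinitely differentiable for smooth, positive single-site densities with tails of index $\alpha<d/(d-1)$. Finally, in two dimensions we show that the density of states depends H\"older continuously on the single-site law in the Wasserstein metric.
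\end{abstract}

\maketitle

\section{Introduction}

The Anderson model \cite{anderson} describes a quantum particle on the lattice $\Z^d$ in a potential whose values are independent random variables with a common density $p$. As the volume grows, the distribution of its eigenvalues converges to a deterministic measure $\mu$. When $p$ is bounded, Wegner \cite{wegner} proved that $\mu$ has a bounded density $\rho$, the \emph{density of states}. This function sets the scale of the eigenvalue spacings, and it is the intensity in the theorems on local spectral statistics \cite{minami}. See \cite{aw,km} for accounts of the subject.

Wegner's bound defines $\rho$ only almost everywhere. It has long been expected that $\rho$ is a regular function, which remains so across a mobility edge. In one dimension and on strips this is a theorem \cite{ck,ks,st}. In higher dimensions it is known for the exactly solvable Cauchy potential \cite{lloyd}, at strong disorder or extreme energies \cite{bckp,cfs,et,kkn}, and in regions where the Green's function is exponentially localized \cite{dkm}. Those methods leave out weak and intermediate disorder in the bulk of the spectrum, even for uniform or Gaussian potentials on $\Z^2$.

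\begin{question}
For $d\geq 2$, is the density of states of the Anderson model continuous at every energy and for every strength of the disorder?
\end{question}

We approach this question as a problem about pushforward measures. The eigenvalue distribution in a box is the image of the law of the potential under the eigenvalue map, and it is a surrogate for $\mu$. The surrogates converge weakly, which by itself says nothing about their densities. Sagiv \cite{sagiv} studied the same difficulty for polynomial chaos surrogates in uncertainty quantification. He showed that the densities converge when the surrogate map is close to the exact one in a sufficiently strong sense, after a small degenerate set has been cut out. He also showed that a weak error bound can be upgraded to a bound on the densities by interpolating it with regularity estimates. We follow this scheme. The obstacle is that our maps, the Green's functions of two large boxes, need not be close near the real axis. We therefore compare them at \emph{complex} values of the potential, where they are close.

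In this work we answer the question affirmatively for $d=2$ (Theorem~\ref{thm:2d}). For a class of heavy-tailed potentials we answer it in every dimension, and obtain infinite differentiability (Theorem~\ref{thm:heavy}). To the best of our knowledge, these are the first continuity results on $\Z^d$, $d\geq2$, that hold at all energies and disorders for potentials without a Cauchy component. The analysis has three parts: an exact representation of the single-site law by a measure in the lower half-plane (Lemmas~\ref{lem:tent} and~\ref{lem:poisson}), a deterministic estimate for absorbing potentials (Lemma~\ref{lem:absorb}), and a percolation bound (Lemma~\ref{lem:perc}). No localization estimate is used. We do not settle the question for light-tailed potentials in $d\geq 3$, and for such potentials in $d=2$ we do not prove differentiability.

\subsection{Paper structure}
Sec.~\ref{sec:pre} introduces the model and reviews earlier results and the sources of our tools. The main theorems are stated in Sec.~\ref{sec:main} and proved in Sec.~\ref{sec:pf}. In Sec.~\ref{sec:wass} we combine them with a transport estimate to control the dependence of $\rho$ on the single-site law. Sec.~\ref{sec:open} contains examples and open problems.

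\section{Preliminaries}\label{sec:pre}

\subsection{The Anderson model and its density of states}
For $x\in\Z^d$ let $|x|=\max_j|x_j|$, and let $\Lambda_L=\{x:|x|\leq L\}$. We write $x\sim y$ for nearest neighbors. The \textbf{Anderson model} is the self-adjoint operator
$$H=A+V \quad\text{on } \ell^2(\Z^d)\,,\qquad (V\psi)_x=v_x\psi_x\,,$$
where the $v_x$ are independent with density $p$. The strength of the disorder is absorbed into $p$. The hopping matrix $A$ is Hermitian, with $|A_{xy}|=1$ if $x\sim y$ and $A_{xy}=0$ otherwise. We assume that every translate of $A$ is conjugate to $A$ by a diagonal unitary matrix. This covers the usual choice $A_{xy}=1$ as well as any constant magnetic field.

The \textbf{density of states measure} $\mu$ is the probability measure with Stieltjes transform
$$m(z)=\int_\R\frac{d\mu(E)}{E-z}=\EE\,\langle\delta_0,(H-z)^{-1}\delta_0\rangle\,,\qquad z\in\C_+=\{\im z>0\}\,.$$
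Let $E_j(v)$ be the eigenvalues of the restriction of $H$ to $\Lambda_L$. The finite-volume measure
$$\mu_L=\frac{1}{|\Lambda_L|}\,\EE\sum_j\delta_{E_j(v)}$$
is the pushforward of the law of $(v,j)$, with $j$ uniform, by the map $(v,j)\mapsto E_j(v)$. It converges weakly to $\mu$ \cite{aw}.

\subsection{Green's functions with complex potentials}
Let $\HH=\{w\in\C:\im w\leq0\}$. For a finite set $\Lambda\ni0$, a potential $w\in\HH^\Lambda$ and $z\in\C_+$, put
$$\psi=(A_\Lambda+w-z)^{-1}\delta_0\,,\qquad g_\Lambda(w,z)=\psi_0\,,\qquad m_\Lambda(z)=\EE\,g_\Lambda(v,z)\,.$$
The inverse exists and has norm at most $1/\im z$. Call a function on $\HH^\Lambda$ \emph{admissible} if it is bounded there and holomorphic in a neighborhood. Then $g_\Lambda(\cdot,z)$ is admissible. Finitely supported vectors form a core for $H$, so $m_\Lambda(z)\to m(z)$ as $\Lambda\uparrow\Z^d$.

Let $f:\Lambda\to\R$. Multiply the equation for $\psi$ by $f\overline\psi$, sum over $\Lambda$, and take imaginary parts. This gives
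\begin{equation}\label{eq:flux}
\sum_x f_x(\im z+|\im w_x|)|\psi_x|^2=f_0\im\psi_0+\sum_{\{x,y\}}(f_x-f_y)\im(\overline{\psi_x}A_{xy}\psi_y)\,,
\end{equation}
where the last sum runs over the edges of $\Lambda$. The choice $f=1$ yields
\begin{equation}\label{eq:ward}
\sum_x|\im w_x|\,|\psi_x|^2\leq|g_\Lambda|\,,\qquad\text{and hence}\qquad|g_\Lambda|\leq\frac1{|\im w_0|}\,.
\end{equation}
We refer to $|\im w_x|$ as the \emph{absorption} at $x$. Replacing $A$ by its transpose $A^{T}$ does not change $g_\Lambda$, and \eqref{eq:flux} and \eqref{eq:ward} hold for $A^T$ as well.

For real $v$ we have $g_\Lambda=(v_0-\zeta)^{-1}$, where $\zeta\in\C_+$ does not depend on $v_0$. Integrating in $v_0$ gives Wegner's bound
\begin{equation}\label{eq:wegner}
0\leq\im m_\Lambda(z)\leq\pi\|p\|_\infty\,.
\end{equation}
Thus, for bounded $p$, the function $m_\Lambda$ is the Stieltjes transform of a density $\sigma_\Lambda\leq\|p\|_\infty$, and $\mu$ has a density $\rho\leq\|p\|_\infty$. By the translation property of $A$, the density of $\mu_L$ is
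\begin{equation}\label{eq:avg}
\rho_L=\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\sigma_{\Lambda_L-x}\,.
\end{equation}

\subsection{Surrogate densities and prior results}
In one dimension, Simon and Taylor \cite{st} and Campanino and Klein \cite{ck} proved that $\rho$ is smooth by transfer-matrix methods, and Klein and Speis \cite{ks} treated strips. For $d\geq2$ the results closest to ours move the integration over the potential into the complex plane. For the Cauchy law this gives an exact formula \cite{lloyd}, and it gives analyticity for any convolution with a Cauchy law. For other analytic densities, Edwards and Thouless \cite{et} and Constantinescu, Fr\"ohlich and Spencer \cite{cfs} combined the deformation with an expansion in the hopping; see also \cite{kkn}. That expansion converges only at strong disorder or large energy. Bovier, Campanino, Klein and Perez \cite{bckp} treated non-analytic densities at strong disorder. Dolai, Krishna and Mallick \cite{dkm} proved differentiability for smooth densities wherever the fractional moments of the Green's function decay exponentially. For Gaussian band matrices, smoothness has been proved by supersymmetric methods with the band width as a large parameter \cite{dl,dps}.

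The following computation is not used later, but it explains the role of the dimension. In \cite[Sec.~5]{sagiv}, densities are compared by interpolating between a weak distance and a Sobolev bound, using an inequality of Chae and Walker \cite{cw}. Maltsev and Schlein \cite{ms} used a related argument for the density of states of Wigner matrices. In our setting, a change of boundary conditions has rank $O(L^{d-1})$, so the distribution functions of $\mu_L$ and $\mu_{2L}$ differ by $O(L^{-1})$. For Gaussian $p$, a shift of the energy is a shift of $|\Lambda_L|$ independent variables, which leads to $\|\rho_L^{(n)}\|_\infty\leq C_nL^{dn/2}$. Interpolating the two bounds gives
\begin{equation}\label{eq:critical}
\|\rho_{2L}-\rho_L\|_\infty\leq C_n\,L^{\frac n{n+1}\left(\frac d2-1\right)}\,.
\end{equation}
This is summable over dyadic $L$ when $d=1$, and it is exactly critical when $d=2$. The same count underlies the Imry--Ma argument for random-field spin systems \cite{awehr,im}.

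To gain a power of $L$ in the critical case, we use an absorption of size $\kappa/|x|$, whose benefit is linear in $\kappa$ and whose cost is quadratic. This device is due to McBryan and Spencer \cite{mcbs}, who used it for two-dimensional spin systems. The exponential weights in Lemma~\ref{lem:absorb} are those of Combes and Thomas \cite{ct} and Agmon \cite{agmon}. Lemma~\ref{lem:perc} is a standard path count from first passage percolation \cite{kesten}.

\subsection{Problem formulation}
We seek bounds on $|m_\Lambda(z)-m(z)|$ that decay as $\Lambda$ grows and are uniform as $\im z\downarrow0$. Together with regularity bounds for $m_\Lambda$, these give both the convergence of the surrogate densities and the regularity of $\rho$. We write $\DD_K=\{z\in\C_+:|z|<K\}$, and $|p|_{BV}$ for the total variation of $p$. Since $p$ is integrable, $\|p\|_\infty\leq|p|_{BV}$. The constants $C,c>0$ may change from line to line. They never depend on $L$, $\Lambda$, $z$ or the magnetic field.

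\section{Main results}\label{sec:main}

In two dimensions, continuity holds with no condition on the energy or on the strength of the disorder:

\begin{theorem}\label{thm:2d}
Let $d=2$. Suppose that for some $B,M\geq1$ and $0<\varepsilon\leq1$,
\begin{equation}\label{eq:hyp}
|p|_{BV}\leq B\,,\qquad\int_\R|v|^\varepsilon p(v)\,dv\leq M\,.
\end{equation}
Let $\theta=c_*\varepsilon B^{-2}$, where $c_*>0$ is an absolute constant. For every $K\geq1$ there is $C=C(K,B,M,\varepsilon)$ such that
\begin{equation}\label{eq:holder}
|m(z)-m(z')|\leq C|z-z'|^\theta\,,\qquad z,z'\in\DD_K\,.
\end{equation}
In particular, $\rho$ is continuous on $\R$, and H\"older continuous with exponent $\theta$ on bounded intervals. Furthermore, for all $L\geq1$,
\begin{equation}\label{eq:fv}
\|\rho_L-\rho\|_{L^\infty(-K,K)}\leq CL^{-\theta}\,.
\end{equation}
\end{theorem}

For heavy-tailed potentials, the restriction on the dimension can be removed:

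\begin{theorem}\label{thm:heavy}
Let $d\geq2$ and $1<\alpha\leq d/(d-1)$. Suppose that $p$ is smooth, that all its derivatives are integrable, and that
\begin{equation}\label{eq:tail}
p(v)\geq c\,(1+|v|)^{-1-\alpha}\,,\qquad v\in\R\,.
\end{equation}
If $\alpha<d/(d-1)$, then $\rho\in C^\infty(\R)$, and there is $\beta>0$ such that for all $n\geq0$ and $L\geq1$,
\begin{equation}\label{eq:spectral}
\|\sigma_{\Lambda_L}-\rho\|_{C^n(\R)}\leq C_n\exp(-L^\beta)\,.
\end{equation}
If $\alpha=d/(d-1)$, then $\rho$ is H\"older continuous on $\R$, and $\|\sigma_{\Lambda_L}-\rho\|_\infty\leq CL^{-\beta}$ for some $\beta>0$.
\end{theorem}

Theorem~\ref{thm:2d} goes beyond the earlier results in two ways. First, it requires no small parameter. If $p$ is replaced by $\lambda^{-1}p(\cdot/\lambda)$ with $\lambda$ small, the theorem still applies, with an exponent of order $\lambda^2$. Second, it allows $p$ to have jumps. For the uniform law, $\rho$ is therefore continuous although $p$ is not. The theorem also shows that in $d=2$ the distribution function of $\mu$ is differentiable at \emph{every} energy, a property which appears as a hypothesis in Minami's theorem on Poisson statistics \cite{minami}.

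Theorem~\ref{thm:heavy} likewise holds at every strength of the disorder, because its hypotheses are invariant under rescaling of $p$. Condition \eqref{eq:tail} is only a lower bound, so tails of index at most $1$ are covered too. The estimate \eqref{eq:spectral} is stated for the density at the center of the box, since $\rho_L$ also contains the contribution of a boundary layer.

The two theorems come from the same balance. An absorption of size $a$ at one site can be introduced at the price of a factor $1+O(a^r)$. Here $r=2$ for densities of bounded variation, and $r=\alpha/(\alpha-1)$ under \eqref{eq:tail}. Absorption of size $a$ throughout a box of side $L$ then costs $\exp(Ca^rL^d)$, and it reduces the influence of the boundary by $\exp(-caL)$. Theorem~\ref{thm:2d} and the last assertion of Theorem~\ref{thm:heavy} are the critical case $r=d$.

\section{Proofs of main results}\label{sec:pf}

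Both proofs rest on the fact that absorption screens the origin from the boundary. Let $\gamma:\Z^d\to[0,1]$ be supported in $\Lambda_L$. Give each edge $\{x,y\}$ of $\Z^d$ the length
$$\frac{\min(\gamma_x,\gamma_y)}{6d}\,,$$
and let $R=R(\gamma)$ be the least total length of a path from $0$ to $\{|x|\geq L\}$.

\begin{lemma}\label{lem:absorb}
Let $\Lambda,\Lambda'\supset\Lambda_L$ be finite, $z\in\C_+$ and $w\in\HH^{\Lambda\cup\Lambda'}$. If $\gamma_x\leq|\im w_x|$ on $\Lambda_L$, then
$$|g_\Lambda(w,z)-g_{\Lambda'}(w,z)|\leq3e^{-R}\left(|g_\Lambda(w,z)|+|g_{\Lambda'}(w,z)|\right)\,.$$
\end{lemma}

\begin{proof}
The claim is trivial if $R\leq1$, so assume that $R>1$. Let $D_x$ be the minimum of $R$ and the distance from $0$ to $x$ for the lengths above. Then $D_0=0$, $D_x=R$ for $|x|\geq L$, and
\begin{equation}\label{eq:lip}
|D_x-D_y|\leq\frac{\min(\gamma_x,\gamma_y)}{6d}\,,\qquad x\sim y\,.
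\end{equation}
Let $\psi=(A_\Lambda+w-z)^{-1}\delta_0$ and $f=e^D$. Since $|e^s-e^t|\leq2e^{\min(s,t)}|s-t|$ for $|s-t|\leq1/6$, we have
$$|f_x-f_y|\leq\frac1{3d}\min(f_x\gamma_x,f_y\gamma_y)\,,\qquad x\sim y\,.$$
Use $|\psi_x\psi_y|\leq\frac12(|\psi_x|^2+|\psi_y|^2)$ and the fact that each site lies on at most $2d$ edges. The edge sum in \eqref{eq:flux} is then at most $\frac13\sum_xf_x\gamma_x|\psi_x|^2$ in absolute value. Hence
\begin{equation}\label{eq:agmon}
\sum_xe^{D_x}\gamma_x|\psi_x|^2\leq\frac32|\psi_0|\,.
\end{equation}
The same bound holds for $\phi=(A^T_{\Lambda'}+w-z)^{-1}\delta_0$, and $\phi_0=g_{\Lambda'}$.

Let $\chi=\min(1,R-D)$. Then $\chi_0=1$ and $\chi$ is supported in $\Lambda_{L-1}$. Multiply the equation for $\psi$ by $\chi\phi$ and the equation for $\phi$ by $\chi\psi$, sum, and subtract. The potential terms cancel, leaving
$$\phi_0-\psi_0=\sum_{x,y\in\Lambda_L}(\chi_x-\chi_y)\,\phi_xA_{xy}\psi_y\,.$$
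The function $\chi$ also satisfies \eqref{eq:lip}, and a pair $x\sim y$ contributes only if $D_x,D_y\geq R-2$. By \eqref{eq:agmon},
$$|\phi_0-\psi_0|\leq\frac16\sum_{x:\,D_x\geq R-2}\gamma_x\left(|\phi_x|^2+|\psi_x|^2\right)\leq\frac{e^2}4\,e^{-R}\left(|\phi_0|+|\psi_0|\right)\,.\qedhere$$
\end{proof}

In our applications the absorption is random, and it may be weak or absent at some sites. The next lemma shows that a small density of such sites is harmless.

\begin{lemma}\label{lem:perc}
There are $\eta,c_0\in(0,1)$ and $C_0$, depending only on $d$, with the following property. Let $L\geq256$ and $b,\kappa\in(0,1]$. Suppose that the $\gamma_x$, $x\in\Lambda_L$, are independent and that
$$\PP\left(\gamma_x\geq\kappa(1+|x|)^{-b}\right)\geq1-\eta\,,\qquad x\in\Lambda_L\setminus\{0\}\,.$$
Then, with probability at least $1-C_0e^{-\sqrt L}$,
$$R\geq c_0\kappa\max(\log L,\,L^{1-b})\,.$$
\end{lemma}

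\begin{proof}
Call an edge \emph{good} if $\gamma_x\geq\kappa(1+|x|)^{-b}$ at both of its endpoints. Let $n$ be a power of $2$ with $\sqrt L\leq n\leq L/2$. Consider the self-avoiding paths with $n$ edges that start on $\{|x|=n\}$ and stay in the shell $\{n\leq|x|\leq2n\}$. There are at most $2d(2n+1)^{d-1}(2d)^n$ of them.

Each such path contains $n/2$ vertex-disjoint edges, and these are good independently, each with probability at least $1-2\eta$. The probability that the path has fewer than $n/4$ good edges is therefore at most $2^{n/2}(2\eta)^{n/4}=(8\eta)^{n/4}$. Choose $\eta$ so that $2d(8\eta)^{1/4}=e^{-2}$. A union bound shows that, with probability at least $1-C_0e^{-\sqrt L}$, all these paths have at least $n/4$ good edges, for all the values of $n$ considered. On this event each of them has length at least
$$\frac n4\cdot\frac{\kappa(3n)^{-b}}{6d}\geq\frac{\kappa\,n^{1-b}}{72d}\,.$$

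A shortest path from $0$ to $\{|x|\geq L\}$ can be taken self-avoiding. For each $n$, consider its segment that ends at the first visit to $\{|x|=2n\}$ and starts at the last earlier visit to $\{|x|=n\}$. These segments are edge-disjoint, and each begins with one of the paths above. There are at least $\frac14\log_2L$ values of $n$, and the largest is at least $L/4$. The claim follows with $c_0=1/(288d)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2d}}

A density of bounded variation is a mixture of uniform densities; see \cite{bcg} for other uses of this fact. We bend each of the underlying intervals into the lower half-plane, keeping its endpoints fixed.

\begin{lemma}\label{lem:tent}
Let $|p|_{BV}\leq B$ with $B\geq1$. There is a random triple $(v,h,s)$, where $v$ has density $p$, $0<h\leq1$ and $s\in\{-1,0,1\}$, such that
\begin{equation}\label{eq:smallball}
\PP(h<\xi)\leq B\xi\,,\qquad\xi>0\,,
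\end{equation}
and such that for every $a\geq0$ and every admissible function $F$ on $\HH$,
\begin{equation}\label{eq:tent}
\EE F(v)=\EE\left[(1-ias)F(v-iah)\right]\,.
\end{equation}
\end{lemma}

\begin{proof}
Take the version of $p$ that equals the smaller of its one-sided limits at every point. It is lower semicontinuous, so for $t>0$ the set $\{p>t\}$ is a disjoint union of bounded open intervals. If $n(t)$ is their number, the coarea formula gives $2\int_0^\infty n(t)\,dt=|p|_{BV}$.

Choose $(v,t)$ uniformly in the region $\{0<t<p(v)\}$, which has area one. Then $v$ has density $p$. Let $I$ be the component of $\{p>t\}$ that contains $v$. Conditionally on $t$ and $I$, the point $v$ is uniform in $I$. Define
$$h_I(u)=\min\{1,\operatorname{dist}(u,\partial I)\}\,,\qquad h=h_I(v)\,,\qquad s=h_I'(v)\,.$$
For $\xi\leq1$, the set $\{u\in I:h_I(u)<\xi\}$ has length at most $2\xi$. Hence $\PP(h<\xi)\leq2\xi\int_0^\infty n(t)\,dt\leq B\xi$. For $\xi>1$ the bound is trivial.

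The curve $u\mapsto u-iah_I(u)$ lies in $\HH$ and has the same endpoints as $I$. By Cauchy's theorem,
$$\int_IF(u)\,du=\int_IF(u-iah_I(u))\,(1-iah_I'(u))\,du\,.$$
Summing over $I$ and integrating in $t$ gives \eqref{eq:tent}.
\end{proof}

Let $\eta,c_0$ be the constants of Lemma~\ref{lem:perc} for $d=2$, and let $L\geq256$. Take independent copies $(v_x,h_x,s_x)$ of the triple in Lemma~\ref{lem:tent}, and set
$$\kappa=\frac{c_0\eta}{10B}\,,\qquad a_x=\frac{\kappa\,\mathbf 1_{\Lambda_L}(x)}{1+|x|}\,,\qquad\gamma_x=a_xh_x\,,\qquad w_x=v_x-i\gamma_x\,.$$
Since $d=2$,
$$\sum_{x\in\Lambda_L}(1+|x|)^{-2}\leq1+8\log(1+L)\leq10\log L\,.$$
Apply \eqref{eq:tent} in each variable in turn, and use $|1-ia_xs_x|\leq e^{a_x^2/2}$. For every admissible function $F$ of finitely many variables we obtain
\begin{equation}\label{eq:deform}
|\EE F(v)|\leq L^{5\kappa^2}\,\EE|F(w)|\,.
\end{equation}
From here on $z,z'\in\DD_K$, and $\Lambda,\Lambda'\supset\Lambda_L$ are finite.

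\medskip\noindent\emph{Step 1: a bound at the origin.}
By \eqref{eq:ward}, $|g_\Lambda(w,z)|\leq1/\gamma_0$. This is not enough, since $1/\gamma_0$ need not be integrable, so we also use a neighboring site. Let $e=(1,0)$, let $S$ consist of $e$ and its three neighbors other than $0$, and put $\gamma_*=\min_S\gamma_x$. The equation for $\psi$ at $e$ expresses $\psi_0$ as a linear combination of the $\psi_x$ with $x\in S$. By the Cauchy--Schwarz inequality and \eqref{eq:ward},
$$|\psi_0|^2\leq\left(3+|w_e-z|^2\right)\sum_{x\in S}|\psi_x|^2\leq\frac{U}{\gamma_*}\,|\psi_0|\,,\qquad U=3+(|v_e|+K+1)^2\,.$$
Put $\tau=\varepsilon/8$ and $q=1+\tau$. A weighted geometric mean of the two bounds gives
\begin{equation}\label{eq:Y}
|g_\Lambda(w,z)|\leq Y:=\gamma_0^{-(1-\tau)}\left(U/\gamma_*\right)^\tau\,.
\end{equation}
We claim that
\begin{equation}\label{eq:Yq}
\EE Y^q\leq C\,.
\end{equation}
The two factors of $Y$ are independent. For the first, $q(1-\tau)=1-\tau^2<1$, so \eqref{eq:smallball} applies. For the second, $2q\tau\leq\varepsilon/2\leq1/2$. Hence $\EE U^{2q\tau}\leq C$ by \eqref{eq:hyp} and $\EE\gamma_*^{-2q\tau}\leq C$ by \eqref{eq:smallball}. The Cauchy--Schwarz inequality now proves \eqref{eq:Yq}. The conjugate exponent satisfies $q'=1+8/\varepsilon\leq9/\varepsilon$.

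\medskip\noindent\emph{Step 2: convergence of the surrogates.}
By \eqref{eq:smallball}, $h_x\geq\eta/B$ with probability at least $1-\eta$. Lemma~\ref{lem:perc} therefore applies with $b=1$ and with $\kappa\eta/B$ in place of $\kappa$. It shows that $R\geq10\kappa^2\log L$ outside an event of probability $C_0e^{-\sqrt L}$. Apply \eqref{eq:deform} to $F=g_\Lambda-g_{\Lambda'}$, and then use Lemma~\ref{lem:absorb}, \eqref{eq:Y} and H\"older's inequality:
$$|m_\Lambda(z)-m_{\Lambda'}(z)|\leq6L^{5\kappa^2}\,\EE\left[Ye^{-R}\right]\leq CL^{5\kappa^2}\left(L^{-10\kappa^2}+e^{-\sqrt L/q'}\right)\,.$$
Letting $\Lambda'\uparrow\Z^2$, we conclude that
\begin{equation}\label{eq:conv}
|m_\Lambda(z)-m(z)|\leq CL^{-5\kappa^2}\,,\qquad z\in\DD_K\,,\quad\Lambda\supset\Lambda_L\,.
\end{equation}

\medskip\noindent\emph{Step 3: regularity of the surrogates.}
Let $\Lambda=\Lambda_L$ and $\Delta=|z-z'|\in(0,1]$, and put $\gamma_{\min}=\min_{\Lambda_L}\gamma_x$. With $\psi=(A_\Lambda+w-z)^{-1}\delta_0$ and $\phi=(A_\Lambda^T+w-z')^{-1}\delta_0$, the resolvent identity reads
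$$g_\Lambda(w,z)-g_\Lambda(w,z')=(z-z')\sum_x\phi_x\psi_x\,.$$
By \eqref{eq:ward} and \eqref{eq:Y}, both $\|\psi\|^2$ and $\|\phi\|^2$ are at most $Y/\gamma_{\min}$. We now cut out the degenerate event $\{\gamma_{\min}<\sqrt\Delta\}$. By \eqref{eq:smallball} and a union bound, its probability is at most $CL^3\sqrt\Delta$. On this event the difference above is at most $2Y$, and off it the difference is at most $Y\sqrt\Delta$. Since $5\kappa^2\leq1$, the estimates \eqref{eq:deform} and \eqref{eq:Yq} give
\begin{equation}\label{eq:reg}
|m_{\Lambda_L}(z)-m_{\Lambda_L}(z')|\leq CL\left(\sqrt\Delta+(L^3\sqrt\Delta)^{1/q'}\right)\leq CL^4\Delta^{1/(2q')}\,.
\end{equation}

\medskip\noindent\emph{Step 4: balancing the two bounds.}
By \eqref{eq:conv} and \eqref{eq:reg},
$$|m(z)-m(z')|\leq CL^{-5\kappa^2}+CL^4\Delta^{1/(2q')}\,,\qquad L\geq256\,.$$
For $L=256\lceil\Delta^{-1/(16q')}\rceil$ the right-hand side is at most $C\Delta^\theta$, with
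$$\theta=\frac{\varepsilon\kappa^2}{30}=c_*\varepsilon B^{-2}\,.$$
This proves \eqref{eq:holder} for $\Delta\leq1$, and the general case follows because $\DD_K$ is bounded and convex. Hence $m$ extends continuously to the real axis, and $\rho(E)=\pi^{-1}\im m(E+i0)$ has the stated regularity.

It remains to prove \eqref{eq:fv}. Let $\ell=\lfloor\sqrt L\rfloor$. By \eqref{eq:wegner} we may assume that $\ell\geq256$. If $|x|\leq L-\ell$, then $\Lambda_L-x\supset\Lambda_\ell$. Letting $\im z\downarrow0$ in \eqref{eq:conv} gives $|\sigma_{\Lambda_L-x}-\rho|\leq C\ell^{-5\kappa^2}$ almost everywhere on $(-K,K)$. The other sites form a fraction at most $C\ell/L$ of the box, and for them $|\sigma_{\Lambda_L-x}-\rho|\leq\|p\|_\infty$. Substituting these bounds into \eqref{eq:avg} proves \eqref{eq:fv}. \qed

\subsection{Proof of Theorem \ref{thm:heavy}}

Put $r=\alpha/(\alpha-1)$, so that $r\geq d$, with equality exactly when $\alpha=d/(d-1)$. Let $\eta$ be the constant of Lemma~\ref{lem:perc}. A heavy tail makes absorption cheaper than in Lemma~\ref{lem:tent}.

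\begin{lemma}\label{lem:poisson}
There are $a_0\in(0,1]$ and $C$ such that for each $0<a\leq a_0$ there is a signed measure $\nu_a$ on $\HH$ with the following properties.
\begin{enumerate}
\item $\int F\,d\nu_a=\int_\R F(v)p(v)\,dv$ for every admissible $F$.
\item Its total variation satisfies $\|\nu_a\|\leq1+Ca^r$.
\item The probability measure $|\nu_a|/\|\nu_a\|$ is supported on the lines $\im w=0$ and $\im w=-a$, and gives the second line mass at least $1-\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a continuous function $p_0$, supported in an interval $[-T,T]$ with $T\geq1$, such that
$$0\leq p_0\leq(1-\eta/4)\,p\,,\qquad\int p_0\geq1-\eta/2\,.$$
Let $P_a(v)=a/(\pi(v^2+a^2))$ be the Poisson kernel. Define $\nu_a$ to have density $p_0(v)$ at the point $v-ia$, and the signed density $p-p_0*P_a$ on the real line. By Poisson's formula,
$$\int_\R F(v-ia)\,p_0(v)\,dv=\int_\R F(v)\,(p_0*P_a)(v)\,dv\,,$$
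which proves (1).

We next bound the negative part of $p-p_0*P_a$. On $[-2T,2T]$ the difference $p-p_0\geq\eta p/4$ is bounded away from zero, and $p_0*P_a\to p_0$ uniformly as $a\to0$. So there is no negative part on this interval when $a$ is small. For $|v|\geq2T$ we have $(p_0*P_a)(v)\leq2a/v^2$. By \eqref{eq:tail}, this is at most $p(v)$ as long as $|v|\leq ca^{-1/(\alpha-1)}$. For small $a$, the negative part therefore has mass at most
$$\int_{|v|>ca^{-1/(\alpha-1)}}\frac{2a}{v^2}\,dv\leq Ca^r\,.$$
Since $\nu_a(\HH)=1$, this proves (2). Finally, the line $\im w=-a$ receives normalized mass at least $(1-\eta/2)/(1+Ca^r)$, which gives (3) when $a_0$ is small.
\end{proof}

At the origin we integrate using an almost analytic extension, as in the Helffer--Sj\"ostrand formula \cite{hs}.

\begin{lemma}\label{lem:hs}
If $u\in W^{2,1}(\R)$ and $F$ is admissible on $\HH$, then
$$\left|\int_\R F(v)u(v)\,dv\right|\leq\left(\|u\|_1+\|u'\|_1+\|u''\|_1\right)\sup_{v\in\R,\ 0<y\leq1}y\,|F(v-iy)|\,.$$
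\end{lemma}

\begin{proof}
The function $J(y)=\int_\R F(v-iy)\left(u(v)-iyu'(v)\right)dv$ is continuous on $[0,1]$. For $y>0$, differentiating and integrating by parts in $v$ gives
$$J'(y)=y\int_\R F(v-iy)\,u''(v)\,dv\,.$$
Now write $J(0)=J(1)-\int_0^1J'(y)\,dy$.
\end{proof}

\medskip\noindent\emph{Step 1: convergence of the surrogates.}
Let $L\geq256$, $b=d/r\leq1$ and $0<\kappa\leq a_0$. For $x\in\Lambda_L\setminus\{0\}$ put $a_x=\kappa(1+|x|)^{-b}$. By Lemma~\ref{lem:poisson},
$$\prod_{x\in\Lambda_L\setminus\{0\}}\|\nu_{a_x}\|\leq\exp\Big(C\kappa^r\sum_{x\in\Lambda_L}(1+|x|)^{-d}\Big)\leq L^{C_1\kappa^r}\,,$$
where $C_1$ does not depend on $\kappa$.

Let $\Lambda,\Lambda'\supset\Lambda_L$ be finite and let $z\in\C_+$. In the expectation of $F=g_\Lambda-g_{\Lambda'}$, replace the law of $v_x$ by $\nu_{a_x}$ for each $x\in\Lambda_L\setminus\{0\}$. This does not change its value. Put $\gamma_x=|\im w_x|$ at these sites and $\gamma_x=0$ elsewhere, so that $R$ does not depend on $w_0$. Lemma~\ref{lem:absorb} and \eqref{eq:ward} give
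$$|F(w)|\leq\frac{6e^{-R}}{|\im w_0|}\,.$$
By Lemma~\ref{lem:hs}, the integral of $F$ against $p(v_0)\,dv_0$ is at most $Ce^{-R}$ in absolute value. Under the product of the measures $|\nu_{a_x}|/\|\nu_{a_x}\|$, the variables $\gamma_x$ satisfy the hypotheses of Lemma~\ref{lem:perc}. Hence
$$|m_\Lambda(z)-m_{\Lambda'}(z)|\leq CL^{C_1\kappa^r}\left(e^{-c_0\kappa\max(\log L,\,L^{1-b})}+e^{-\sqrt L}\right)\,.$$
Since $r>1$, we can fix $\kappa$ so small that $C_1\kappa^r\leq c_0\kappa/2$. Take $\Lambda=\Lambda_L$, and let first $\Lambda'\uparrow\Z^d$ and then $\im z\downarrow0$. We obtain
\begin{equation}\label{eq:conv2}
\|\sigma_{\Lambda_L}-\rho\|_{L^\infty(\R)}\leq
\begin{cases}
CL^{-c}\,,&r=d\,,\\
C\exp(-cL^{\beta_0})\,,&r>d\,,
\end{cases}
\end{equation}
where $\beta_0=\min(1/2,\,1-d/r)$.

\medskip\noindent\emph{Step 2: regularity of the surrogates.}
Let $\Lambda=\Lambda_L$. A real shift of the energy is a shift of the potential:
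$$m_\Lambda(z+t)=\int g_\Lambda(v,z)\prod_{x\in\Lambda}p(v_x+t)\,dv\,,\qquad t\in\R\,.$$
Differentiating $n$ times at $t=0$ produces $|\Lambda|^n$ terms of the form
$$\int g_\Lambda(v,z)\prod_{x\in\Lambda}p^{(n_x)}(v_x)\,dv\,,\qquad\sum_xn_x=n\,.$$
Integrate first in $v_0$, using Lemma~\ref{lem:hs} and \eqref{eq:ward}. At most $n$ of the remaining factors have $L^1$ norm different from $1$, so each term is bounded by a constant $C_n$. Thus $|m_\Lambda^{(n)}|\leq C_nL^{dn}$ on $\C_+$ for every $n$. It follows that $m_\Lambda$ and all its derivatives extend continuously to the real axis, and that
\begin{equation}\label{eq:reg2}
\|\sigma_{\Lambda_L}^{(n)}\|_\infty\leq C_nL^{dn}\,.
\end{equation}

\medskip\noindent\emph{Step 3: interpolation.}
By \eqref{eq:conv2} and \eqref{eq:reg2}, $\rho$ is a uniform limit of continuous functions. If $r=d$, the same two bounds give
$$|\rho(E)-\rho(E')|\leq CL^{-c}+CL^d|E-E'|\,.$$
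For $|E-E'|\leq1$, choosing $L$ of order $|E-E'|^{-1/(2d)}$ proves H\"older continuity.

If $r>d$, apply the Landau--Kolmogorov inequality $\|f^{(n)}\|_\infty^2\leq C_n\|f\|_\infty\|f^{(2n)}\|_\infty$ to $f=\sigma_{\Lambda_{L+1}}-\sigma_{\Lambda_L}$. This gives
$$\|\sigma_{\Lambda_{L+1}}-\sigma_{\Lambda_L}\|_{C^n(\R)}\leq C_nL^{dn}\exp(-cL^{\beta_0}/2)\,.$$
The right-hand side is summable in $L$, so $\rho\in C^n(\R)$ for every $n$. Summing the tail of the series proves \eqref{eq:spectral} with $\beta=\beta_0/2$. The finitely many values $L<256$ are absorbed into the constants. \qed

\section{A Wasserstein stability result for $d=2$}\label{sec:wass}

We now ask how an error in the law of the potential affects the density of states. For two densities $p$ and $\tilde p$, let
$$\was_1(p,\tilde p)=\inf\EE|v-\tilde v|\,,$$
where the infimum is over all couplings of $v\sim p$ and $\tilde v\sim\tilde p$. Hislop and Marx \cite{hm} and Shamis \cite{shamis} proved that $\mu$ and its distribution function depend continuously on the single-site law in metrics of this type. As in \cite[Sec.~5]{sagiv}, such a weak estimate becomes an estimate for the densities once their regularity is known. Theorem~\ref{thm:2d} supplies that regularity.

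\begin{theorem}\label{thm:wass}
Let $d=2$, and let $p$ and $\tilde p$ both satisfy \eqref{eq:hyp}. Let $\rho$ and $\tilde\rho$ be the corresponding densities of states, for the same hopping matrix. Then for every $K\geq1$,
$$\sup_{|E|\leq K}|\rho(E)-\tilde\rho(E)|\leq C\,\was_1(p,\tilde p)^{\frac\theta{2+\theta}}\,,$$
where $\theta$ is as in Theorem~\ref{thm:2d} and $C=C(K,B,M,\varepsilon)$.
\end{theorem}

\begin{proof}
Put $\omega=\was_1(p,\tilde p)$. By \eqref{eq:wegner} we may assume that $0<\omega\leq1$. Couple the potentials optimally and independently at each site, and list the eigenvalues in increasing order. Lidskii's inequality \cite[Ch.~III]{bhatia} bounds the $\ell^1$ distance between the spectra of two Hermitian matrices by the trace norm of their difference. Hence
$$\sum_j|E_j(v)-E_j(\tilde v)|\leq\sum_{x\in\Lambda_L}|v_x-\tilde v_x|\,.$$
For $z=E+iy$, the function $t\mapsto(t-z)^{-1}$ on $\R$ is bounded and has Lipschitz constant $y^{-2}$. Taking expectations, dividing by $|\Lambda_L|$ and letting $L\to\infty$, we obtain $|m(z)-\tilde m(z)|\leq\omega y^{-2}$. For $|E|\leq K$ and $0<y\leq1$, the bound \eqref{eq:holder} on $\DD_{K+2}$ then gives
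$$|\rho(E)-\tilde\rho(E)|\leq Cy^\theta+\omega y^{-2}\,.$$
Take $y=\omega^{1/(2+\theta)}$.
\end{proof}

\section{Examples and open questions}\label{sec:open}

Theorem~\ref{thm:2d} applies to the uniform law on $[-\lambda,\lambda]$ and to the Gaussian law of variance $\lambda^2$, for every $\lambda>0$. By Theorem~\ref{thm:wass}, in both cases $\rho$ is locally H\"older continuous jointly in $(\lambda,E)\in(0,\infty)\times\R$.

The magnetic case shows that Theorem~\ref{thm:2d} cannot be obtained from localization. Suppose that $A$ has a spectral gap with nonzero Hall conductance, and that the disorder is bounded and weak enough to keep the gap open. The Hall conductance is constant on intervals where the fractional moments of the Green's function decay exponentially \cite{ag}, so this decay must fail at some energy. The density of states is continuous at that energy too.

Theorem~\ref{thm:heavy} applies to the symmetric $\alpha$-stable laws and to the Student densities proportional to $(1+v^2)^{-(1+\alpha)/2}$, at any scale. For $\alpha>1$ these laws have a finite mean, so they have no Cauchy convolution factor. In three dimensions the density of states is smooth for $\alpha<3/2$, and it is H\"older continuous for $\alpha=3/2$. This includes arbitrarily weak disorder, where extended states are expected.

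The main remaining problem is continuity for light-tailed potentials in $d\geq3$. It cannot be reached by improving Lemma~\ref{lem:tent}, because the quadratic cost is optimal when $p$ has a finite variance $S^2$. Indeed, let $0<a\leq2S$, and let $\nu$ be a complex measure on $\HH$ that reproduces $p$ on admissible functions. Suppose that $|\nu|/\|\nu\|$ gives mass at least $1/2$ to $\{\im w\leq-a\}$. Testing with $F(w)=e^{-itw}$, where $t=a/(4S^2)$, gives
$$1-\frac{S^2t^2}2\leq|\EE e^{-itv}|\leq\|\nu\|\,\frac{1+e^{-ta}}2\leq\|\nu\|\left(1-\frac{ta}4\right)\,,$$
and hence $\|\nu\|\geq1+a^2/(32S^2)$.

There may be room in Lemma~\ref{lem:absorb} instead. That lemma treats the particle as ballistic, so that an absorption of size $1/L$ is needed to screen a distance $L$. For a diffusing particle, an absorption of size $L^{-2}$ should suffice, and the exponent of the total cost would be of order $L^{d-4}$. This is only a heuristic, but it suggests that diffusive upper bounds on transport would give smoothness for Gaussian potentials in $d=2$ and $d=3$. It would also be interesting to know whether Theorem~\ref{thm:2d} holds for every bounded single-site density, and whether its exponent can be chosen independently of the disorder.

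\end{document}
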